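\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The braid group $B_4$ over the Gaussian integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the kernel of the Lawrence--Krammer representation of $B_4$ at $q=-1$, $t=i$ is generated by the square of the full twist. It follows that $B_4$ and $\Aut F_2$ are linear over $\Zz$, and that the braid group of a necklace with three rings embeds in $\GL_6(\Zz[i])$. We also compute the kernel at an infinite sequence of roots of unity: for odd $m\ge5$, the mapping class group of the five-punctured sphere modulo $m$-th powers of Dehn twists is linear. The proof is a global Torelli theorem for a variation of Hodge structure of weight two.
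\end{abstract}

\maketitle

\section{Introduction}

Loops of $n$ distinct unordered points in the plane form the braid group $B_n$. Loops of $n$ rings threaded on a movable circle in space form the \emph{braid group of a necklace}. Bellingeri and Bodin \cite{BB} identified the second group with a central quotient of a finite index subgroup of $B_{n+1}$. They described its action on a free group and observed that it is linear.

This observation rests on the theorem of Bigelow \cite{Bi} and Krammer \cite{K1,K2} that Lawrence's representation \cite{La} of $B_n$ is faithful. So does the linearity of $\Aut F_2$ \cite{DFG,Ba}, which is the last linear group among the $\Aut F_n$ \cite{FP}. The representation depends on two parameters $q$ and $t$, and the proofs of faithfulness use a transcendental parameter. It is therefore natural to ask whether braid groups are groups of \emph{integer} matrices. For $B_3$ this is classical, since $B_3$ embeds in $\mathrm{SL}_2(\Zz)\times\Zz$. For $n\ge4$, no faithful representation over a number field was known, as far as we are aware. Scherich \cite{Sc} found algebraic specializations with discrete image, but discreteness does not determine the kernel.

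This article answers the question for $n=4$. Our main result (Theorem \ref{th:main}) says that at $q=-1$, $t=i$ the only braids lost by the Lawrence--Krammer representation are the even powers of the full twist. These are exactly the braids that become trivial as motions of a necklace, so we get a faithful representation of the three-ring necklace group in $\GL_6(\Zz[i])$. We deduce that $B_4$ embeds in $\GL_{14}(\Zz)$ and that $\Aut F_2$ is linear over $\Zz$ (Corollary \ref{cor:Z}).

The point $(-1,i)$ is a limit of pairs of roots of unity, indexed by the odd integers $m\ge5$. Our second result (Theorem \ref{th:mod}) computes the projective kernel at each of them: it is generated by the $m$-th powers of Dehn twists.

The method goes back to Picard, Deligne--Mostow \cite{DM} and Thurston \cite{Th}, who studied the Burau and Gassner representations through period maps to a complex ball; see also \cite{Mc}, \cite{Dl} for kernels obtained in this way, and \cite{DE} for quantum representations. Here the period map is not open: it sends a complex surface into $\Pp^5$. It is however \emph{spacelike} for the invariant Hermitian form, and at our parameters the induced metric is complete. We show that this forces it to be injective. The last step is a complex analogue of the fact that complete spacelike surfaces are graphs \cite{Me,CTT}, and it is close to Filip's use of gradient flows of Hodge norms \cite{Fi}. We do not use the faithfulness of the generic representation. The argument does not extend to $n\ge5$ (Remark \ref{rk:five}), and it does not address the linearity of welded braid groups \cite{Ba,BS}.

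Section \ref{sec:pairs} defines the representation and states the two theorems. Section \ref{sec:hodge} describes the Hodge structure, and Section \ref{sec:inj} proves that the period map is injective. The consequences are collected in Section \ref{sec:cor}. Section \ref{sec:proof} contains the proof of completeness.

\section{Necklaces and pairs of points}\label{sec:pairs}

\subsection{The groups}

The center of $B_4$ is generated by the full twist $c=(\sigma_1\sigma_2\sigma_3)^4$. The braids whose first strand returns to its starting point form the circular braid group $CB_3$, that is, the braid group of three points in $\Cc\setminus\{0\}$. The rotation $\zeta\in CB_3$ by a third of a turn satisfies $\zeta^3=c$. By \cite[Theorem 2.3]{BB}, the braid group of the necklace $\mathcal L_3$ is
\begin{equation}\label{eq:necklace}
\pi_1(\Conf\mathcal L_3)\cong CB_3/\langle c^2\rangle .
\end{equation}
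The affine braid group $\tilde A_2$ consists of the elements of $CB_3$ with total winding number zero around the origin. It meets $\langle c\rangle$ trivially.

We write $\Mod$ for the mapping class group of the sphere with five marked points, which may be permuted. The stabilizer of one point is $B_4/\langle c\rangle$. Every Dehn twist about an essential curve is conjugate in $\Mod$ to $\sigma_1^2$. Let $N_m$ be the normal subgroup generated by $\sigma_1^{2m}$, and set $N_\infty=1$.

\subsection{The Lawrence--Krammer representation}

Let $p=\{p_1,\dots,p_4,\infty\}$ be five points of $\Pp^1$, and let $U_p$ be the space of unordered pairs $\{u_1,u_2\}$ of distinct points of $\Pp^1\setminus p$. We set
\[
s_1=u_1+u_2,\quad s_2=u_1u_2,\quad \delta=(u_1-u_2)^2,\quad P(u)=\prod_{j=1}^4(u-p_j).
\]
In $\mathrm{Sym}^2\Pp^1=\Pp^2$, the surface $U_p$ is the complement of the conic $\delta=0$ and of five tangent lines. Each line consists of the pairs containing a given point of $p$, and one of them is the line at infinity.

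For $q,t\in\Cc^*$, consider the multivalued forms on $U_p$ that are multiplied by $q$ around each of the four finite lines and by $t$ around the conic. They are the forms with values in a rank one local system $\mathcal V$. We put
\[
H=H_p=H^2(U_p;\mathcal V).
\]
A braid is represented by a compactly supported diffeomorphism of $\Cc$. It acts on $U_p$, and it lifts uniquely to $\mathcal V$ so as to fix the fiber over a base point near infinity. This defines
\[
\rho:B_4\longrightarrow\GL(H).
\]
For generic parameters, $\rho$ is Krammer's six-dimensional representation \cite[Theorem 4.1]{Bi}. This holds up to duality, inversion of both parameters and the sign of $t$; none of these conventions will matter. Krammer's matrices \cite{K2} give
\begin{equation}\label{eq:cubic}
\rho(c)=q^8t^2,\qquad (T-1)(T-q^2)(T-q^4t^2)=0\quad\text{for } T=\rho(\sigma_1^2).
\end{equation}

\begin{theorem}\label{th:main}
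Let $q=-1$ and $t=\pm i$. In a suitable basis, $\rho$ takes values in $\GL_6(\Zz[i])$. Its kernel is the cyclic group generated by $c^2$.
\end{theorem}

\subsection{Five points on the sphere}

From now on $m$ is an odd integer $\ge5$ or $m=\infty$. We set
\[
\eps=\frac1m,\qquad \mu=\frac{1-\eps}2,\qquad \nu=\frac{1+5\eps}4,\qquad \kappa=2-4\nu=1-5\eps,
\]
and we take $q=e^{-2\pi i\mu}$, $t=e^{-2\pi i\nu}$. For $m=\infty$ this is $(q,t)=(-1,-i)$.

Since $5\mu+2\nu=3$, the monodromy around the line at infinity is $(q^4t^2)^{-1}=q$. The five points therefore play the same role. An isomorphism between rank one local systems is unique up to a scalar, so the projectivization of $\rho$ extends to
\[
\bar\rho:\Mod\longrightarrow\PGL(H).
\]

\begin{theorem}\label{th:mod}
The kernel of $\bar\rho$ is $N_m$, and its image is discrete.
\end{theorem}

We begin with the easy inclusion.

\begin{lemma}\label{lem:dim}
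The map $H^k_c(U_p;\mathcal V)\to H^k(U_p;\mathcal V)$ is an isomorphism for all $k$, and $\dim H=6$. The identities \eqref{eq:cubic} hold at our parameters, and $N_m\subset\ker\bar\rho$.
\end{lemma}

\begin{proof}
Blow up twice at each of the five points of tangency. The boundary of $U_p$ becomes a divisor with simple normal crossings, and the monodromies around its components are $q$, $t$, $qt$ and $q^2t^2$. None of them is $1$, because $\mu,\nu\in(0,1)$ and $\mu+\nu\in[\frac34,\frac9{10}]$. The first assertion follows. As $U_p$ is affine, the cohomology is then concentrated in degree $2$. Its dimension is the Euler characteristic $\chi(U_p)=\binom{-3}{2}=6$.

The space $U_p$ has the homotopy type of a finite $2$-complex. Hence $H^2(U_p;\Cc[q^{\pm1},t^{\pm1}])$ commutes with specialization. Its fiber at our parameters has the generic dimension, so it is locally free there. Thus the character of $\rho$ and the identities \eqref{eq:cubic} specialize.

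For finite $m$, the number $q$ is a primitive $m$-th root of unity and $q^4t^2=q^{-1}$. The roots $1,q^2,q^{-1}$ in \eqref{eq:cubic} are distinct, so $T^m=1$.
\end{proof}

\section{The Hodge structure}\label{sec:hodge}

\subsection{Hodge numbers}

Let $\lambda$ be an affine function of $(s_1,s_2)$. Consider the multivalued forms
\begin{align*}
\Omega&=\big(P(u_1)P(u_2)\big)^{-\mu}\,\delta^{-\nu}\,ds_1\wedge ds_2,\\
\Omega^\vee_\lambda&=\lambda\,\big(P(u_1)P(u_2)\big)^{\mu-1}\,\delta^{\nu-1}\,ds_1\wedge ds_2 .
\end{align*}
The first has values in $\mathcal V$ and the second in $\mathcal V^\vee\cong\overline{\mathcal V}$. By Lemma \ref{lem:dim}, Poincar\'e duality gives a pairing $\langle\cdot,\cdot\rangle$ between $H^2(U_p;\mathcal V)$ and $H^2(U_p;\mathcal V^\vee)$. It also gives a Hermitian form $h(v,w)=\langle v,\bar w\rangle$ on $H_p$.

\begin{lemma}\label{lem:hodge}
There is an $h$-orthogonal Hodge decomposition
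\[
H_p=H^{2,0}\oplus H^{1,1}\oplus H^{0,2},
\]
with summands of dimensions $1$, $2$, $3$. The form $h$ is positive on $H^{2,0}$ and $H^{0,2}$, and negative on $H^{1,1}$. The line $H^{2,0}$ is spanned by $\Omega$, and $H^{0,2}$ consists of the conjugates of the $\Omega_\lambda^\vee$.
\end{lemma}

\begin{proof}
Let $N$ be an even common denominator of $\mu$ and $\nu$. Let $Y_p\to U_p$ be the abelian cover obtained by adjoining $N$-th roots of $\delta$ and of the four functions $(u_1-p_j)(u_2-p_j)$. Choose a smooth equivariant projective compactification $\overline Y_p$ that maps to $\Pp^1\times\Pp^1$.

The space $H_p$ is the eigenspace of a nontrivial character in $H^2(Y_p;\Cc)$. On this eigenspace, the composite
\[
H^2_c(Y_p)\longrightarrow H^2(\overline Y_p)\longrightarrow H^2(Y_p)
\]
is an isomorphism by Lemma \ref{lem:dim}. So $H_p$ is identified with a Hodge substructure of $H^2(\overline Y_p;\Cc)$ \cite{De}. It is orthogonal to an invariant K\"ahler class, and the signs of $h$ follow from the Hodge--Riemann relations.

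The kernel of the second arrow is spanned by classes of curves. Hence $H^{2,0}$ is the space of all square integrable holomorphic $2$-forms with values in $\mathcal V$. The conjugate of $H^{0,2}$ is the corresponding space for $\mathcal V^\vee$.

The form $\Omega$ has poles of order $\mu$ along the five lines and of order $\nu$ along the conic. If $R\,\Omega$ is square integrable, the function $R$ has no pole, so it is constant. The form $\Omega_1^\vee$ has poles of order $1-\mu$ along the four finite lines and of order $1-\nu$ along the conic, and a zero of order $\mu$ at infinity. If $R\,\Omega_1^\vee$ is square integrable, then $R$ is affine.

Conversely these forms are square integrable. On $\Pp^1\times\Pp^1$, the worst singularities of their squared moduli are
\begin{equation}\label{eq:model}
|z_1z_2|^{-1+\eps}|z_1-z_2|^{\kappa}\qquad\text{and}\qquad |z_1z_2|^{-1-\eps}|z_1-z_2|^{-\kappa}.
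\end{equation}
Both are integrable near $0\in\Cc^2$: each of the three factors has a pole of order less than $2$, and the total order is less than $4$. The dimension of $H^{1,1}$ is therefore $6-1-3=2$.
\end{proof}

We denote by $\|\cdot\|$ the Hodge norm, obtained by changing the sign of $h$ on $H^{1,1}$. On holomorphic forms it is the $L^2$ norm.

\subsection{The period map}

Let $M$ be the moduli space of five ordered points of $\Pp^1$, and let $\overline M$ be its Deligne--Mumford compactification. We use the coordinates
\[
(p_1,\dots,p_4,\infty)=(0,ab,b,1,\infty).
\]
The set $W=\{(a,b)\in\Cc^2: a\ne1,\ b\neq1,\ ab\ne1\}$ is open in $\overline M$, and $M$ is the part of $W$ where $ab\ne0$. The symmetric group $S_5$ permutes transitively the boundary curves of $\overline M$, and also their crossing points. So the translates of $W$ cover $\overline M$. Meridians of the boundary curves are Dehn twists.

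The spaces $H_p$ form a polarized variation of Hodge structure over $M$, and $\Omega$ is a holomorphic section of $H^{2,0}$. By Griffiths transversality, differentiation along a tangent vector $\xi$ induces maps
\[
\theta_\xi:H^{2,0}\longrightarrow H^{1,1},\qquad \theta_\xi:H^{1,1}\longrightarrow H^{0,2},
\]
and $\theta_\xi\theta_\eta=\theta_\eta\theta_\xi$. We use two standard facts about period maps.
\begin{itemize}
\item[(S)] \emph{Schwarz lemma} \cite{GS}. For a polarized variation of Hodge structure on a disk, $\|\theta_\eta\|$ is at most a constant times the Poincar\'e length of $\eta$. The constant depends only on the Hodge numbers.
\item[(R)] \emph{Removable singularities} \cite[\S9]{Gr}. A single-valued period map, defined on the complement of a normal crossing divisor in a complex manifold, extends holomorphically.
\end{itemize}

The universal cover of $M$ is the Teichm\"uller space $\mathcal T$, on which $\Mod$ acts faithfully and properly. For $m=\infty$ we put $X=\mathcal T$.

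For finite $m$, let $X\to\overline M$ be the branched cover that completes $\mathcal T/N_m\to M$. The winding numbers of $a$ and $b$ modulo $m$ vanish on $N_m$. Hence $N_m$ meets the local fundamental group at $a=b=0$ exactly in $(m\Zz)^2$. It follows that $X$ is a complex manifold, on which $a^{1/m}$ and $b^{1/m}$ give local coordinates over $W$.

In both cases $X$ is connected, and $\Mod/N_m$ acts on it faithfully and properly. For finite $m$ the action is cocompact.

A point of $\mathcal T$ identifies $H_p$ with the fixed space $H$, up to a scalar. By Lemma \ref{lem:dim} and (R), we obtain a Hodge decomposition of $(H,h)$ for every $x\in X$. The \emph{period map}
\[
\Pi:X\longrightarrow\Pp(H),\qquad x\longmapsto H^{2,0}_x
\]
is holomorphic and $\bar\rho$-equivariant. For a tangent vector $\xi$ and a local generator $\Omega$ of $H^{2,0}$, we set
\[
|\xi|=\frac{\|\theta_\xi\Omega\|}{\|\Omega\|}.
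\]
This is a smooth Hermitian semi-metric on $X$, invariant under $\Mod$.

\begin{proposition}\label{prop:complete}
The semi-metric $|\cdot|$ is a complete Hermitian metric on $X$.
\end{proposition}

The proof is a computation of a different nature from the rest of the argument, and we give it in Section \ref{sec:proof}.

\section{Injectivity of the period map}\label{sec:inj}

The form $h$ has signature $(4,2)$. The point of the next proof is that its negative index equals $\dim X$.

\begin{theorem}\label{th:torelli}
The period map $\Pi:X\to\Pp(H)$ is injective.
\end{theorem}

\begin{proof}
Fix $x_0\in X$ and let $Z=H^{1,1}_{x_0}$. Let $\pi:H\to Z$ be the $h$-orthogonal projection, and give $Z$ the norm $\|z\|_Z^2=-h(z,z)$. We define a smooth function on $X$ by
\[
r(x)=\frac{\|\pi\Omega\|_Z^2}{h(\Omega,\Omega)},\qquad 0\ne\Omega\in H_x^{2,0}.
\]
If $\Pi(x)=\Pi(x_0)$ then $r(x)=0$. It is therefore enough to show that $x_0$ is the only zero of $r$.

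Since $h$ is positive on $Z^\perp$, every $w\in H^{1,1}_x$ satisfies
\[
\|w\|^2=-h(w,w)\le\|\pi w\|^2_Z .
\]
Taking $w=\theta_\xi\Omega$, we get
\begin{equation}\label{eq:expand}
\|\pi\theta_\xi\Omega\|_Z\ \ge\ |\xi|\,\|\Omega\| .
\end{equation}
By Proposition \ref{prop:complete}, the map $\xi\mapsto\pi\theta_\xi\Omega$ from $T_xX$ to $Z$ is injective. Both spaces have dimension $2$, so it is an isomorphism. Hence there is a unique smooth vector field $V$ on $X$ such that
\[
\pi\theta_V\Omega=\pi\Omega .
\]
By \eqref{eq:expand} it satisfies $|V|\le\sqrt r$.

At a given point $x$, choose the holomorphic generator $\Omega$ so that its first derivatives at $x$ are $h$-orthogonal to $\Omega$. The derivative along $\xi$ is then $\theta_\xi\Omega$, and $h(\Omega,\Omega)$ is stationary at $x$. This has two consequences. First, $dr(V)=2r$, where $V$ is regarded as a real vector field. Second, the holomorphic map $\pi\Omega$ has invertible differential at $x$, so the zeros of $r$ are isolated.

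Let $\varphi_s$ be the flow of $-V$. Along it,
\[
r(\varphi_s(x))=e^{-2s}r(x),
\]
and the speed is at most $e^{-s}\sqrt{r(x)}$. As the metric is complete, the flow exists for all $s\ge0$. It converges locally uniformly as $s\to\infty$. The limit is a continuous retraction of $X$ onto the discrete set $r^{-1}(0)$. Since $X$ is connected, this set is a single point.
\end{proof}

The proof also gives the estimate
\begin{equation}\label{eq:dist}
d(x,x_0)\le\sqrt{r(x)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:mod}]
If $\bar\rho(\gamma)=1$ then $\Pi\circ\gamma=\Pi$. By Theorem \ref{th:torelli}, $\gamma$ acts trivially on $X$, so $\gamma\in N_m$. The converse is in Lemma \ref{lem:dim}.

For discreteness, choose $x_0$ with trivial stabilizer in $\Mod/N_m$. If $\bar\rho(\gamma_k)\to1$, then $r(\gamma_kx_0)\to0$, and $\gamma_kx_0\to x_0$ by \eqref{eq:dist}. The action is proper, so $\gamma_k\in N_m$ for large $k$.
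\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The two values of $t$ give complex conjugate representations, so we may take $m=\infty$. The local system and the lifts of braids are defined over $\Zz[i]$. The cohomology with these coefficients, modulo torsion, is an invariant free $\Zz[i]$-module of rank $6$.

By Theorem \ref{th:mod}, the kernel of $\rho$ is contained in $\langle c\rangle$. Finally $\rho(c)=q^8t^2=-1$.
\end{proof}

\section{Integral representations}\label{sec:cor}

\begin{corollary}\label{cor:Z}
\begin{enumerate}
\item The braid group $\pi_1(\Conf\mathcal L_3)$ of the necklace with three rings and the affine braid group $\tilde A_2$ embed in $\GL_6(\Zz[i])$.
\item The braid group $B_4$ embeds in $\GL_{14}(\Zz)$.
\item The groups $\Aut F_2$ and $\Mod$ are linear over $\Zz$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{th:main} and \eqref{eq:necklace}.

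For the second, regard $\rho$ as a representation in $\GL_{12}(\Zz)$. Add to it the representation that sends each $\sigma_j$ to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, which is faithful on $\langle c\rangle$.

For the third, $B_4/\langle c\rangle$ acts faithfully by conjugation on the lattice $M_6(\Zz[i])$. This group has index $5$ in $\Mod$, and index $2$ in $\Aut F_2$ \cite{DFG}. Inducing the representation finishes the proof.
\end{proof}

The result can also be read on the usual matrices.

\begin{corollary}
The representation of $B_4$ given by Krammer's matrices at $q=-1$, $t=i$ has kernel $\langle c^2\rangle$. The one-variable specialization $q=-1$, over $\Zz[t^{\pm1}]$, is faithful.
\end{corollary}

\begin{proof}
Let $K$ be the kernel at $(-1,i)$. By the proof of Lemma \ref{lem:dim}, this specialization has the same character as $\rho$, up to the conventions already mentioned. So $\rho(K)$ is unipotent.

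By Theorem \ref{th:main}, the image of $K$ in $B_4/\langle c\rangle\subset\Aut F_2$ is then a nilpotent normal subgroup. It meets the free group of inner automorphisms trivially, so it centralizes that group, and so it is trivial. Both assertions now follow, because $c$ acts by $q^8t^2$.
\end{proof}

\begin{corollary}
For every odd $m\ge5$, the group $\Mod/N_m$ is isomorphic to a discrete subgroup of $\mathrm{PU}(4,2)$. In particular it is linear and residually finite.
\end{corollary}

\begin{proof}
The representation $\bar\rho$ preserves $h$ up to positive scalars. Apply Theorem \ref{th:mod} and Malcev's theorem.
\end{proof}

\begin{remark}
A finite index subgroup of $\Mod/N_m$ is the fundamental group of Hirzebruch's $(\Zz/m)^5$-cover of $\overline M$ \cite{Hi}. For $m=5$ this surface is a ball quotient, and linearity is classical \cite{Hi,DM}.
\end{remark}

\begin{remark}\label{rk:five}
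With $n$ strands, the form $\Omega$ requires $(n+1)\mu+2\nu=3$. Collisions of two points are cusps when $\mu=\frac12$, and we need $\nu>0$. Together these conditions force $n\le4$. We do not know whether $B_n$ is linear over $\Zz$ for $n\ge5$.
\end{remark}

\section{Proof of Proposition \ref{prop:complete}}\label{sec:proof}

We bound the first derivative of the period map from below by computing its second derivative exactly.

\subsection{The second derivative}

A tangent vector $\xi$ to $M$ is given by the velocities $\xi_j$ of the points $p_j$. We regard $\lambda$ as a symmetric function of $(u_1,u_2)$, affine in each variable.

\begin{lemma}\label{lem:yukawa}
There is a constant $C_0\ne0$, independent of $p$, such that
\[
\langle\theta_\xi\theta_\eta\Omega,\Omega^\vee_\lambda\rangle
=C_0\sum_{j,k=1}^4\xi_j\eta_k\,\frac{\lambda(p_j,p_k)}{P'(p_j)P'(p_k)} .
\]
\end{lemma}

\begin{proof}
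Both sides are symmetric, so we may assume $\xi=\eta$. Choose a smooth function $v:\Cc\to\Cc$ with compact support, equal to $\xi_j$ near $p_j$. For small $\tau$, the map $f_\tau(u)=u+\tau v(u)$ induces a diffeomorphism $U_p\to U_{p+\tau\xi}$.

Let $\Omega_\tau$ be the pullback of the form $\Omega$ of $U_{p+\tau\xi}$. Its class is the parallel transport of the class of that form to $H_p$. Since $\Omega^\vee_\lambda$ annihilates $H^{2,0}\oplus H^{1,1}$, we have
\begin{equation}\label{eq:taylor}
\langle[\Omega_\tau],\Omega^\vee_\lambda\rangle=\tfrac12\tau^2\langle\theta_\xi\theta_\xi\Omega,\Omega^\vee_\lambda\rangle+O(\tau^3).
\end{equation}

We claim that the left side equals $\int_{U_p}\Omega_\tau\wedge\Omega^\vee_\lambda$. On $\Pp^1\times\Pp^1$, up to the choice of a branch,
\[
\Omega=\big(P(u_1)P(u_2)\big)^{-\mu}(u_1-u_2)^{\kappa/2}\,du_1\wedge du_2 .
\]
The map $f_\tau$ is holomorphic near the five points of $p$. We examine $\Omega_\tau$ near a point of $\Pp^1\times\Pp^1$, in three cases.
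\begin{itemize}
\item If both coordinates lie in $p$, then $\Omega_\tau$ is holomorphic and square integrable there.
\item If exactly one coordinate lies in $p$, then $\Omega_\tau$ is the product of a smooth $1$-form and of $z^{-\mu}dz$, where $z$ is a local coordinate at that point. The second factor is holomorphic on $\overline Y_p$.
\item Elsewhere $\Omega_\tau$ is bounded, because $\kappa\ge0$.
\end{itemize}
So $\Omega_\tau$ lifts to a bounded form on $\overline Y_p$, closed outside a divisor. It is therefore closed as a current. Its class in $H^2(\overline Y_p)$ restricts to $[\Omega_\tau]$ on $Y_p$. Two classes with the same restriction differ by classes of curves, and these pair to zero with a holomorphic $2$-form. This proves the claim.

Only the part of $\Omega_\tau$ of type $(0,2)$ contributes to the integral. It comes from the term
\[
\tau^2v_{\bar u}(u_1)v_{\bar u}(u_2)\,d\bar u_1\wedge d\bar u_2
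\]
of $df_\tau(u_1)\wedge df_\tau(u_2)$. The support of $v_{\bar u}$ avoids $p$, and
\[
\frac{f_\tau(u_1)-f_\tau(u_2)}{u_1-u_2}=1+O(\tau)
\]
uniformly. The fractional powers in $\Omega_\tau$ and $\Omega^\vee_\lambda$ thus cancel up to a factor $1+O(\tau)$. Up to a nonzero universal constant, the integral is
\[
\tau^2\int_{\Cc^2}\frac{v_{\bar u}(u_1)\,v_{\bar u}(u_2)\,\lambda(u_1,u_2)}{P(u_1)P(u_2)}+O(\tau^3).
\]
Apply the Cauchy--Pompeiu formula in each variable and compare with \eqref{eq:taylor}.
\end{proof}

In our coordinates $P(u)=u(u-ab)(u-b)(u-1)$. Put
\[
l_a(u)=b(a-1)(u-1),\qquad l_b(u)=(b-1)(u-ab).
\]
The residues of $l_a/P$ at the moving points $ab$ and $b$ are $1/(ab)$ and $-1/b$. Those of $l_b/P$ are $0$ and $1/b$. From now on we take
\[
\lambda=l_a(u_1)l_b(u_2)+l_b(u_1)l_a(u_2).
\]
Lemma \ref{lem:yukawa} then reads
\begin{equation}\label{eq:yukawa}
\langle\theta_\xi\theta_\eta\Omega,\Omega^\vee_\lambda\rangle
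=C_0\Big(\frac{da}a(\xi)\,\frac{db}b(\eta)+\frac{db}b(\xi)\,\frac{da}a(\eta)\Big).
\end{equation}

\subsection{Two integrals}

Fix a compact set $K\subset W$. The letter $C$ denotes positive constants that depend only on $K$ and $m$. We set $\Lambda(a)=1$ if $m$ is finite, and $\Lambda(a)=1+\big|\log|a|\big|$ if $m=\infty$.

\begin{lemma}\label{lem:norms}
On $K\cap M$ we have $\|\Omega\|\,\|\Omega^\vee_\lambda\|\le C\,|ab|^{-\eps}\Lambda(a)\Lambda(b)$.
\end{lemma}

\begin{proof}
Up to constant factors,
\begin{align*}
\|\Omega\|^2&=\int_{\Cc^2}|P(u_1)P(u_2)|^{-1+\eps}\,|u_1-u_2|^{\kappa},\\
\|\Omega_\lambda^\vee\|^2&=\int_{\Cc^2}|\lambda|^2\,|P(u_1)P(u_2)|^{-1-\eps}\,|u_1-u_2|^{-\kappa}.
\end{align*}
Let $A=\min(|a|,1)$ and $B=\min(|b|,1)$. On $K$ these are comparable to $|a|$ and $|b|$. For $R>0$ put
\[
Q(R)=R\,\max(R,AB)\max(R,B)\max(R,1).
\]

We first reduce to radial integrals. On $K$ we have $|p_j-p_k|\ge C^{-1}\max(|p_j|,|p_k|)$ for $j\ne k$. Cut $\Cc^2$ into products of dyadic annuli $R_j\le|u_j|\le2R_j$. On such a product, $|P(u_j)|$ is comparable to $Q(R_j)$ and $|u_1-u_2|$ to $\max(R_1,R_2)$, except near their zeros.

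After rescaling the annuli, the zeros of $P$ are uniformly separated. The singularities of the integrands are then bounded by the integrable models \eqref{eq:model}, with uniform constants. So, at the cost of a constant factor, we may replace $|P(u_j)|$ by $Q(|u_j|)$ and $|u_1-u_2|$ by $\max(|u_1|,|u_2|)$.

Next we separate the variables. For $|u|=R$,
\[
|l_a(u)|\le CB\max(R,1),\qquad |l_b(u)|\le C\max(R,AB).
\]
Let $\bar R$ be the point of the interval $[AB,1]$ nearest to $R$. Then
\[
\max(R_1,R_2)^\kappa\le R_1^\kappa+R_2^\kappa,\qquad
\max(R_1,R_2)^{-\kappa}\le(\bar R_1/R_1)^{\kappa/2}\,(R_2\bar R_2)^{-\kappa/2}.
\]
For the second inequality it suffices to check that $R_1\bar R_2/\bar R_1\le\max(R_1,R_2)$. This is clear if $\bar R_2\le\bar R_1$. Otherwise $R_1\le\bar R_1$ and $\bar R_2\le R_2$, and it is clear again.

By the symmetry in $u_1$ and $u_2$, we obtain
\[
\|\Omega\|^2\le CI_1I_2,\qquad\|\Omega^\vee_\lambda\|^2\le CI_3I_4,\qquad I_k=\int_0^\infty F_k(R)\,\frac{dR}R,
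\]
where
\begin{align*}
F_1&=R^2Q^{-1+\eps}, & F_3&=R^2B^2\max(R,1)^2(\bar R/R)^{\kappa/2}Q^{-1-\eps},\\
F_2&=R^{2+\kappa}Q^{-1+\eps}, & F_4&=R^2\max(R,AB)^2(R\bar R)^{-\kappa/2}Q^{-1-\eps}.
\end{align*}
Each $F_k$ is continuous, and is a constant times a power of $R$ on each of four intervals. The exponents and the maxima are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc|c}
 &(0,AB]&[AB,B]&[B,1]&[1,\infty)&\max F_k\\ \hline
F_1&1+\eps&2\eps&-1+3\eps&-2+4\eps&B^{-1+3\eps}\\
F_2&2-4\eps&1-3\eps&-2\eps&-1-\eps&B^{-2\eps}\\
F_3&\frac{1+3\eps}2&-2\eps&-1-3\eps&-\frac{1+3\eps}2&A^{-2\eps}B^{1-3\eps}\\
F_4&\frac{1+3\eps}2&1+3\eps&2\eps&-\frac{1+3\eps}2&1
\end{array}
\]
If $0<\eps\le\frac15$, no exponent vanishes, and $I_k\le C\max F_k$. If $\eps=0$, one exponent vanishes in each row. This costs a factor $\Lambda(a)$ for $F_1$ and $F_3$, and a factor $\Lambda(b)$ for $F_2$ and $F_4$. The product of the four maxima is $(AB)^{-2\eps}$, and the lemma follows.
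\end{proof}

\subsection{End of the proof}

Let $\eta=b\,\partial/\partial b$ at a point of $K\cap M$. We claim that
\begin{equation}\label{eq:schwarz}
\|\theta_\eta\|\le C\,|b|^\eps/\Lambda(b).
\end{equation}
Keep $a$ fixed and let $b$ vary. If $b$ is bounded away from $0$, apply (S) to a disk of fixed radius around $b$.

If $b$ is small, use instead a disk of fixed radius around $0$. The variation of Hodge structure is defined on its $m$-fold branched cover when $m$ is finite, and on the universal cover of the punctured disk when $m=\infty$. In the Poincar\'e metric of this cover, $\eta$ has length at most $C|b|^\eps/\Lambda(b)$. So (S) gives \eqref{eq:schwarz} in this case too.

Combining \eqref{eq:yukawa}, \eqref{eq:schwarz} and Lemma \ref{lem:norms}, we get for every tangent vector $\xi$
\[
|C_0|\,\Big|\frac{da}a(\xi)\Big|
=|\langle\theta_\eta\theta_\xi\Omega,\Omega^\vee_\lambda\rangle|
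\le\|\theta_\eta\|\,|\xi|\,\|\Omega\|\,\|\Omega^\vee_\lambda\|
\le C\,|a|^{-\eps}\Lambda(a)\,|\xi| .
\]
The same argument with $\eta=a\,\partial/\partial a$ bounds $\frac{db}b(\xi)$. Therefore, on $K\cap M$,
\begin{equation}\label{eq:lower}
C\,|\xi|\ \ge\ \frac{|a|^\eps}{\Lambda(a)}\Big|\frac{da}a(\xi)\Big|+\frac{|b|^\eps}{\Lambda(b)}\Big|\frac{db}b(\xi)\Big| .
\end{equation}
The semi-metric is invariant under $S_5$. We may choose $K$ so that the translates of its interior cover $\overline M$.

Suppose that $m$ is finite. The right side of \eqref{eq:lower} is $m\big(|d(a^{1/m})(\xi)|+|d(b^{1/m})(\xi)|\big)$. By continuity, $|\cdot|$ is positive definite on all of $X$. It is complete because $\Mod$ acts cocompactly by isometries.

Suppose that $m=\infty$. By \eqref{eq:lower}, the metric on $M$ is bounded below by a smooth metric on $\overline M$. So a path of finite length has a limit in $\overline M$. By \eqref{eq:lower} again, $\log\Lambda(a)$ and $\log\Lambda(b)$ have bounded gradient on $K\cap M$, so this limit is not on the boundary. Hence $M$ is complete, and so is its universal cover $X$. \qed

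\begin{thebibliography}{CTT}

\bibitem[Ba]{Ba} V.~G. Bardakov, \emph{The structure of the group of conjugating automorphisms and the linear representation of the braid groups of some manifolds}, arXiv:math/0301247.

\bibitem[BB]{BB} P.~Bellingeri, A.~Bodin, \emph{The braid group of a necklace}, Math. Z. 283 (2016).

\bibitem[BS]{BS} P.~Bellingeri, A.~Souli\'e, \emph{A note on representations of welded braid groups}, arXiv:2001.04272.

\bibitem[Bi]{Bi} S.~Bigelow, \emph{Braid groups are linear}, J. Amer. Math. Soc. 14 (2001).

\bibitem[CTT]{CTT} B.~Collier, N.~Tholozan, J.~Toulisse, \emph{The geometry of maximal representations of surface groups into $\mathrm{SO}_0(2,n)$}, Duke Math. J. 168 (2019).

\bibitem[De]{De} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DM]{DM} P.~Deligne, G.~D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

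\bibitem[DE]{DE} B.~Deroin, B.~Eynard, \emph{Toledo invariants of topological quantum field theories}, preprint (2022).

\bibitem[Dl]{Dl} E.~Dlugie, \emph{The Burau representation and shapes of polyhedra}, Algebr. Geom. Topol. 24 (2024).

\bibitem[DFG]{DFG} J.~Dyer, E.~Formanek, E.~Grossman, \emph{On the linearity of automorphism groups of free groups}, Arch. Math. 38 (1982).

\bibitem[Fi]{Fi} S.~Filip, \emph{Uniformization of some weight 3 variations of Hodge structure, the Anosov property, and Lyapunov exponents}, preprint (2021).

\bibitem[FP]{FP} E.~Formanek, C.~Procesi, \emph{The automorphism group of a free group is not linear}, J. Algebra 149 (1992).

\bibitem[Gr]{Gr} P.~Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES 38 (1970).

\bibitem[GS]{GS} P.~Griffiths, W.~Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. 123 (1969).

\bibitem[Hi]{Hi} F.~Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983.

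\bibitem[K1]{K1} D.~Krammer, \emph{The braid group $B_4$ is linear}, Invent. Math. 142 (2000).

\bibitem[K2]{K2} D.~Krammer, \emph{Braid groups are linear}, Ann. of Math. 155 (2002).

\bibitem[La]{La} R.~Lawrence, \emph{Homological representations of the Hecke algebra}, Comm. Math. Phys. 135 (1990).

\bibitem[Mc]{Mc} C.~McMullen, \emph{Braid groups and Hodge theory}, Math. Ann. 355 (2013).

\bibitem[Me]{Me} G.~Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem[Sc]{Sc} N.~Scherich, \emph{Discrete real specializations of sesquilinear representations of the braid groups}, Algebr. Geom. Topol. 23 (2023).

\bibitem[Th]{Th} W.~Thurston, \emph{Shapes of polyhedra and triangulations of the sphere}, Geom. Topol. Monogr. 1 (1998).

\end{thebibliography}

\end{document}
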